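\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\dot H^1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Global well-posedness and scattering for the energy-critical Choquard equation in $\R^{1+3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global well-posedness and scattering for the energy-critical Choquard (generalized Hartree) equation in three space dimensions, for every order of the Riesz potential and without symmetry assumptions. The result covers all finite energy data in the defocusing case and all data below the ground state in the focusing case. The proof combines induction on energy with a frequency-localized interaction Morawetz estimate. Coercivity of this estimate comes from the positivity of a nonlocal virial functional associated with dilations in two of the three variables. The truncation errors are controlled by a maximal function bound for the $\dot B^{-1}_{\infty,\infty}$ norm of minimal energy blow up solutions.
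\end{abstract}

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{eq}
\left\{\begin{aligned}
iu_t+\Delta u&=\mu F(u)\quad\text{in }\R\times\R^3,\\
u(0)&=u_0\in\HH(\R^3),
\end{aligned}\right.
\end{equation}
where $u$ is complex-valued and
\[
F(u)=\big(|x|^{-\gamma}*|u|^p\big)|u|^{p-2}u,\qquad 0<\gamma<3,\quad p=6-\gamma .
\]
This is the Choquard, or generalized Hartree, equation; see \cite{MVS} for its background. It is defocusing if $\mu=1$ and focusing if $\mu=-1$. The value $\gamma=1$ gives the Newtonian kernel. A solution on an interval $I$ is a function $u\in C(I;\HH)$ with $\nabla u\in L^2_{loc}(I;L^6)$ such that, for $t,t_0\in I$,
\begin{equation}\label{duhamel}
u(t)=e^{i(t-t_0)\Delta}u(t_0)-i\mu\int_{t_0}^te^{i(t-s)\Delta}F(u(s))\,ds .
\end{equation}

The flow conserves the energy
\[
E(u)=\frac12\|\nabla u\|_2^2+\frac{\mu}{2p}\mathcal P(u),\qquad
\mathcal P(u)=\iint\frac{|u(x)|^p|u(x')|^p}{|x-x'|^\gamma}\,dxdx' .
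\]
Both the equation and the energy are invariant under $u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)$, so the problem is energy-critical.

The sharp Hardy--Littlewood--Sobolev and Sobolev inequalities \cite{Lieb,Tal} show that $\mathcal P(u)/\|\nabla u\|_2^{2p}$ is maximized by $W(x)=c_\gamma(1+|x|^2)^{-1/2}$. We fix $c_\gamma>0$ by requiring $\mathcal P(W)=\|\nabla W\|_2^2$. Then
\begin{equation}\label{sharp}
\mathcal P(u)\le\big(\|\nabla u\|_2/\|\nabla W\|_2\big)^{2p-2}\|\nabla u\|_2^2 ,
\end{equation}
and the ground state $W$ is a stationary solution of the focusing equation.

The corresponding problem for the power nonlinearity has a long history. Bourgain \cite{B99} introduced induction on energy for the radial defocusing equation. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT08} removed the symmetry by localizing their interaction Morawetz estimate \cite{CKSTT04} in frequency. In the focusing case, Kenig and Merle \cite{KM} proved scattering below the ground state for radial data. General data were treated by Killip and Visan \cite{KV10} in dimensions $n\ge5$, by Dodson \cite{D19} for $n=4$, and recently by Su and Zhao \cite{SZ} for $n=3$.

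Among nonlocal equations, the cubic energy-critical Hartree equation, which exists only for $n\ge5$, was treated by Miao, Xu and Zhao \cite{MXZ} in the defocusing case and by Li, Miao and Zhang \cite{LMZ} in the focusing case. For the generalized Hartree equation, we refer to Arora and Roudenko \cite{AR20,AR22} for local theory, blow up criteria and intercritical scattering. Guzm\'an and Xu \cite{GX} studied the three-dimensional energy-critical problem for radial data, and for general data when the nonlinearity carries a weight that decays at infinity. In both of these settings a minimal counterexample cannot move. To our knowledge, the translation-invariant problem \eqref{eq} has remained open for general data.

Two difficulties arise. The first is the sign of the focusing term. A Morawetz weight must have bounded gradient, so at large distances its Hessian is close to a multiple of a projection of rank two. Thus only two components of the gradient are available to dominate the nonlinearity, and \eqref{sharp} does not suffice. For a nonlocal interaction, the term to be dominated also depends on the direction of the projection. We show in Lemma \ref{planar} that the resulting functional is nevertheless positive below the ground state, in every direction. As in \cite{SZ}, our weight is quadratic at short distances and linear at large ones, the transition radius depends on time, and a weighted Sobolev inequality is applied to the focusing term. We choose the radius by smoothing the frequency scale of the solution, an idea of Dodson \cite{D15,D19}.

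The second difficulty is that the mass may be infinite, so that low frequencies must be removed. Adapting the decay argument of Killip and Visan \cite{KV10,KV12}, we show that a minimal counterexample is bounded in $\dot B^{-1}_{\infty,\infty}$. We then bound this norm by a maximal function in time. This single quantity controls all truncation errors, and no long-time Strichartz estimate is needed.

Our main result is the following.

\begin{theorem}\label{main}
Let $0<\gamma<3$ and $u_0\in\HH(\R^3)$. If $\mu=-1$, assume that
\begin{equation}\label{below}
E(u_0)<E(W),\qquad\|\nabla u_0\|_2<\|\nabla W\|_2 .
\end{equation}
Then \eqref{eq} has a unique global solution, and
\[
\|\nabla u\|_{L^2_tL^6_x(\R\times\R^3)}\le C(\gamma,E(u_0)).
\]
\end{theorem}

By Lemma \ref{local} below, this bound implies scattering.

\begin{corollary}
Under the same assumptions there are $u_\pm\in\HH$ such that $\|u(t)-e^{it\Delta}u_\pm\|_{\HH}\to0$ as $t\to\pm\infty$.
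\end{corollary}

The threshold in \eqref{below} is sharp, since $W$ does not scatter.

We now fix notation. Implicit constants may depend on $\gamma$ and on a bound for the $\HH$ norms of the functions involved. From Section 5 on, they may also depend on the compact set $\mathcal K$ of Section 3. Note that $3<p<6$. We write
\[
K(x)=|x|^{-\gamma},\qquad\Phi(u)=K*|u|^p,\qquad g(u)=|u|^{p-2}u,
\]
so that $F=\Phi g$ and $g$ is $C^2$ as a map of $\R^2$. For an interval $I$, put
\[
\|u\|_{S(I)}=\|\nabla u\|_{L^2_tL^6_x(I\times\R^3)},\qquad
\|u\|_{X(I)}=\|u\|_{L^\infty_t\HH_x(I\times\R^3)}+\|u\|_{S(I)} .
\]
A \emph{symmetry} is a map $f\mapsto\lambda^{1/2}f(\lambda(\cdot-x_0))$. The Hardy--Littlewood maximal function of $f$, on $\R$ or on $\R^3$, is $f^*$. For $\omega\in S^2$ we set $\Pi_\omega=\mathrm{Id}-\omega\otimes\omega$.

For $M\in2^{\mathbb Z}$, let $P_M$, $P_{\le M}$, $P_{>M}$ be the usual smooth Littlewood--Paley projections. Optimizing $|f|\lesssim\|P_{\le M}f\|_\infty+M^{-1}|\nabla f|^*$ in $M$ at each point gives the refined Sobolev inequalities \cite{GMO}
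\begin{align}
\|f\|_4^2&\lesssim\|\nabla f\|_2\,\sup_MM^{-1}\|P_Mf\|_\infty,\label{ref4}\\
\|f\|_6^3&\lesssim\|\nabla f\|_2\,\big(\sup_MM^{-1/2}\|P_Mf\|_\infty\big)^2.\label{ref6}
\end{align}

Section 2 contains the local and perturbation theory. In Section 3 we reduce Theorem \ref{main} to four propositions. These are proved in the remaining sections: compactness in Section 4, decay of low frequencies in Section 5, the interaction Morawetz estimate in Section 6, and the argument with the mass in Section 7.

\section{Strichartz estimates and stability in $\R^{1+3}$}

\begin{lemma}[Endpoint Strichartz estimates, \cite{KT}]\label{str}
For $t_0\in I$,
\begin{gather*}
\|u\|_{X(I)}\lesssim\|u(t_0)\|_{\HH}+\|(i\partial_t+\Delta)u\|_{L^1_t\HH_x(I\times\R^3)},\\
\Big\|\int_Ie^{-is\Delta}G(s)\,ds\Big\|_2\lesssim\|G\|_{L^2_tL^{6/5}_x(I\times\R^3)}.
\end{gather*}
\end{lemma}

\begin{lemma}[Nonlinear estimates]\label{nl}
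There is $\theta\in(0,1)$ such that, for $u,v$ in a bounded subset of $\HH$,
\begin{gather}
\|\Phi(u)\|_{6/\gamma}+\|\nabla\Phi(u)\|_{6/(\gamma+2)}+\|F(u)\|_{6/5}\lesssim1,\label{n1}\\
\|F(u)\|_1\lesssim\big\||u|^{p-1}\big\|_{6/p}\lesssim\|u\|_4^2,\label{n2}\\
\|F(u)\|_2\lesssim\|\nabla u\|_6,\qquad\|F(u)\|_{\HH}\lesssim\|u\|_6^2\|\nabla u\|_6^2,\label{n3}\\
\|F(u)-F(v)\|_{\HH}\lesssim n\|\nabla d\|_6+n^{2-\theta}\|\nabla d\|_6^\theta\|\nabla d\|_2^{1-\theta},\label{n4}
\end{gather}
where $d=u-v$ and $n=\|\nabla u\|_6+\|\nabla v\|_6$.
\end{lemma}

\begin{proof}
By the Hardy--Littlewood--Sobolev inequality, convolution with $K$ maps $L^{6/p}$ to its dual $L^{6/\gamma}$. With H\"older's inequality and $\frac p6=\frac12+\frac{p-3}6$, this gives \eqref{n2} and the bounds for $\Phi$ and $F$ in \eqref{n1}. For $\nabla\Phi$, apply the Hardy--Littlewood--Sobolev inequality to $\nabla K*|u|^p$ if $\gamma<2$. If $\gamma>2$, apply it to $K*\nabla|u|^p$, where $\nabla|u|^p\in L^{6/(p+2)}$. If $\gamma=2$, then $\nabla\Phi$ is a multiple of the Riesz transform of $|u|^4\in L^{3/2}$.

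Splitting $K$ at the radius $(\|u\|_6/\|u\|_\infty)^2$ gives $\|\Phi(u)\|_\infty\lesssim\|u\|_\infty^\gamma$. Since $\nabla|u|^p=p\re(\overline{g(u)}\nabla u)$, we also have
\[
\|\nabla\Phi(u)\|_{6/\gamma}\lesssim\|g(u)\|_{6/(p-3)}\lesssim\|u\|_\infty^2 .
\]
Now \eqref{n3} follows from $\|u\|_\infty^2\lesssim\|u\|_6\|\nabla u\|_6$ and the product estimate
\begin{equation}\label{prod}
\|\nabla(\Psi G)\|_2\le\|\Psi\|_\infty\|\nabla G\|_2+\|\nabla\Psi\|_{6/\gamma}\|G\|_{6/(p-3)} .
\end{equation}

To prove \eqref{n4}, we rescale so that $n=1$. Then $u,v$ are bounded in $L^6\cap L^\infty$. Fix $q\in(6,10)$ with $\frac1q>\frac{p-5}6$, and put $\delta=\|\nabla d\|_6+\|d\|_q$. Then $\|d\|_r\lesssim\delta$ for $q\le r\le\infty$. If $\frac1s=\frac{p-1}6+\frac1q$, then $K\in L^1+L^{s'}$, so
\[
\|\Phi(u)-\Phi(v)\|_\infty\lesssim\big\||u|^p-|v|^p\big\|_{L^s\cap L^\infty}\lesssim\delta .
\]
Hence $\|\Phi(u)g'(u)-\Phi(v)g'(v)\|_\infty\lesssim\delta$. Moreover $\Phi(v)g'(v)$ is bounded in $L^{3/2}\cap L^\infty\subset L^3$. Thus the first term of $\nabla F(u)=\Phi(u)g'(u)\nabla u+g(u)\nabla\Phi(u)$ changes by $O(\delta)$ in $L^2$ when $u$ is replaced by $v$. So does the second, because
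\begin{gather*}
\|g(u)-g(v)\|_{6/(p-3)}\lesssim\|d\|_{6(p-1)/(p-3)}\lesssim\delta,\\
\big\|\nabla(|u|^p-|v|^p)\big\|_{6/p}\lesssim\delta\|\nabla u\|_2+\|g(v)\|_{6/(p-1)}\|\nabla d\|_6\lesssim\delta .
\end{gather*}
Finally, $\|d\|_q\lesssim\|\nabla d\|_6^\theta\|\nabla d\|_2^{1-\theta}$ with $\theta=\frac12-\frac3q$.
\end{proof}

\begin{lemma}[Local theory and long time perturbation]\label{local}\
\begin{enumerate}
\item[(i)] Each $u_0\in\HH$ generates a unique maximal solution $u$ on an interval $(T_-,T_+)$. Its energy is constant. If $u(t)\in L^2$ at one time, then $\|u(t)\|_2$ is constant. If $u_0$ is small, then $\|u\|_{X(\R)}\lesssim\|u_0\|_{\HH}$.
\item[(ii)] If $\|u\|_{X([0,T_+))}<\infty$, then $T_+=\infty$ and $e^{-it\Delta}u(t)$ converges in $\HH$ as $t\to\infty$.
\item[(iii)] Given $A,\varepsilon>0$, there is $\delta>0$ with the following property. Suppose that $0\in I$, $\tilde u\in C(I;\HH)$, $\|\tilde u\|_{X(I)}\le A$, and
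\[
\|u_0-\tilde u(0)\|_{\HH}+\|(i\partial_t+\Delta)\tilde u-\mu F(\tilde u)\|_{L^1_t\HH_x(I\times\R^3)}\le\delta .
\]
Then $u$ exists on $I$ and $\|u-\tilde u\|_{X(I)}\le\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $u,v$ are bounded in $L^\infty_t\HH_x$ and $\sigma=\|u\|_{S(J)}+\|v\|_{S(J)}\le1$, then \eqref{n3} and \eqref{n4} give, on $J$,
\[
\|F(u)\|_{L^1_t\HH_x}\lesssim\sigma^2,\qquad\|F(u)-F(v)\|_{L^1_t\HH_x}\lesssim\sigma\|u-v\|_{X(J)} .
\]
With Lemma \ref{str}, the contraction principle gives existence, uniqueness and the small data bound. In (ii), $F(u)\in L^1_t\HH_x$, so $e^{-it\Delta}u(t)$ converges at $T_+$, and a finite $T_+$ would not be maximal. For (iii), divide $I$ into $O_A(1)$ intervals on which $\|\tilde u\|_S$ is small, and apply the difference estimate on each in turn. Finally, $F(u)\in L^1_{loc}H^1\cap L^2_{loc}L^2$ by \eqref{n3}. This propagates the $L^2$ property and justifies the usual proofs of the conservation laws \cite{Ca}.
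\end{proof}

\section{Outline of the proof of the spacetime bound}

\subsection{Zeroth stage: The critical energy}

If $\mu=1$, let $\mathcal A=\HH$ and $E_*=\infty$. If $\mu=-1$, let $\mathcal A$ be the set defined by \eqref{below} and $E_*=E(W)$. In the latter case \eqref{sharp} gives
\begin{equation}\label{trap}
E(f)\ge\Big(\frac y2-\frac{y^p}{2p}\Big)\|\nabla W\|_2^2,\qquad y=\frac{\|\nabla f\|_2^2}{\|\nabla W\|_2^2}.
\end{equation}
The right side increases on $[0,1]$ and equals $E(W)$ at $y=1$. Hence $\mathcal A$ is invariant under the flow, and $y$ stays away from $1$ on $\mathcal A\cap\{E\le e\}$ for each $e<E_*$. Also,
\begin{equation}\label{coer}
E(f)\ge\tfrac13\|\nabla f\|_2^2\qquad\text{if }\mu=1\text{ or }\|\nabla f\|_2\le\|\nabla W\|_2 .
\end{equation}

Let $\Sigma(e)$ be the supremum of $\|u\|_{S((T_-,T_+))}$ over maximal solutions with data in $\mathcal A$ and energy at most $e$. It is finite for small $e$. By Lemma \ref{local}(ii), it suffices to show that it is finite for all $e<E_*$. We assume from now on that this is false, so that
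\[
0<E_c:=\sup\{e:\Sigma(e)<\infty\}<E_* .
\]

\begin{definition}
A minimal energy blow up solution is a maximal solution with data in $\mathcal A$, energy $E_c$, and $\|u\|_{S((T_-,0])}=\|u\|_{S([0,T_+))}=\infty$. The set of initial data of such solutions is denoted by $\mathcal B$.
\end{definition}

The set $\mathcal B$ is invariant under the flow, symmetries and complex conjugation.

\subsection{First stage: Compactness}

\begin{proposition}[Compactness modulo symmetries]\label{PS}
Let $u_n$ be maximal solutions with data in $\mathcal A$ and $\limsup E(u_n)\le E_c$. Suppose that their $S$ norms on both sides of $t=0$ tend to infinity (infinite values being allowed). Then, after applying symmetries, a subsequence of $u_n(0)$ converges in $\HH$ to an element of $\mathcal B$.
\end{proposition}

This is proved in Section 4. By the definition of $E_c$ and time translation, such a sequence exists, so $\mathcal B\ne\emptyset$.

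For $0\ne f\in\HH$, define $N(f)>0$ by $\|e^{N(f)^{-2}\Delta}f\|_{\HH}=\frac12\|f\|_{\HH}$. This function is continuous, and a symmetry with parameter $\lambda$ multiplies it by $\lambda$. Put
\[
\mathcal K=\big\{\phi\in\mathcal B:\ N(\phi)=1,\ |e^\Delta\phi(0)|=\|e^\Delta\phi\|_\infty\big\}.
\]
Since $e^\Delta\phi$ is continuous and vanishes at infinity, every element of $\mathcal B$ is a symmetric image of an element of $\mathcal K$. The set $\mathcal K$ is compact. Indeed, apply Proposition \ref{PS} to a sequence in $\mathcal K$. The first normalization forces the scaling parameters to converge, and the second then forces the translations to be bounded.

The next corollary follows the standard reductions in \cite{KV10,TVZ}.

\begin{corollary}\label{ap}
There is a minimal energy blow up solution $u$ such that, with $N(t)=N(u(t))$, the following hold for $0\le t<T_+$. First,
\begin{equation}\label{param}
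u(t,x)=N(t)^{1/2}\phi_t\big(N(t)(x-x(t))\big),\qquad\phi_t\in\mathcal K,\quad N(t)\ge1 .
\end{equation}
Second, there is $\delta_0>0$ such that
\begin{equation}\label{const}
|s-t|\le\delta_0N(t)^{-2}\ \Longrightarrow\ s\in(T_-,T_+)\text{ and }\tfrac12N(t)\le N(s)\le2N(t).
\end{equation}
Third, as a weak limit in $\HH$,
\begin{equation}\label{nowaste}
u(t)=\lim_{t'\uparrow T_+}i\mu\int_t^{t'}e^{i(t-s)\Delta}F(u(s))\,ds .
\end{equation}
\end{corollary}

\begin{proof}
Take any minimal energy blow up solution. If $\inf_{t\ge0}N(t)>0$, rescaling gives \eqref{param}. Otherwise choose $t_n\uparrow T_+$ with $N(t_n)=\min_{[0,t_n]}N$. Along a subsequence, $\phi_{t_n}$ converges to some $v(0)\in\mathcal K$. Let $s<0$ belong to the lifespan of the corresponding solution $v$, and put $s_n=t_n+sN(t_n)^{-2}$. By Lemma \ref{local}(iii), $\|u\|_{S([s_n,t_n])}$ is bounded. Since $\|u\|_{S([0,t_n])}\to\infty$, we have $s_n>0$ for large $n$. Thus $N(v(s))=\lim N(s_n)/N(t_n)\ge1$, and $\overline{v(-t)}$ satisfies \eqref{param}.

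Property \eqref{const} follows by scaling from the compactness of $\mathcal K$ and the continuity of the flow.

For \eqref{nowaste}, we must show that $e^{-it_n\Delta}u(t_n)\rightharpoonup0$ whenever $t_n\uparrow T_+$. By compactness and density we may replace $\phi_{t_n}$ by a fixed $\phi$ with $\hat\phi\in C_c^\infty(\R^3\setminus\{0\})$. Along a subsequence with $N(t_n)\to\infty$, the Fourier supports leave every compact set. Along a subsequence with $N(t_n)$ bounded, \eqref{const} gives $t_n\to\infty$, and the dispersive estimate gives convergence to zero in $L^\infty$.
\end{proof}

Except in Section 4, $u$ now denotes the solution of Corollary \ref{ap}. We write $\lambda(t)=N(t)^{-1}\le1$ and $F=F(u)$.

\subsection{Second stage: Decay and the Morawetz estimate}

Define
\[
\beta(t)=\sup_MM^{-1}\|P_Mu(t)\|_\infty .
\]
By \eqref{n2} and \eqref{ref4},
\begin{equation}\label{Fbeta}
\|F(t)\|_1\lesssim\|u(t)\|_4^2\lesssim\beta(t).
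\end{equation}
Functions on $[0,\infty)$ are extended by zero, and for $T>0$ we put
\[
[f]_T^2=\sup_{T'\ge T}\frac1{T'}\int_0^{T'}|f(t)|^2\,dt .
\]

\begin{proposition}[Decay of low frequencies]\label{decay}
If $T_+=\infty$, then $\beta$ is bounded on $[0,\infty)$, and $[\beta]_T\lesssim[\lambda^{1/2}]_T$ uniformly in $T>0$.
\end{proposition}

\begin{proposition}[Frequency-localized interaction Morawetz estimate]\label{mor}
If $T_+=\infty$, then for every $\varepsilon>0$ there is $C_\varepsilon$ such that
\[
\int_0^T\lambda(t)\,dt\le C_\varepsilon+\varepsilon\int_0^T\beta(t)^2\,dt\qquad\text{for all }T>0 .
\]
\end{proposition}

These are proved in Sections 5 and 6.

\begin{corollary}\label{finite}
If $T_+=\infty$, then $F\in L^2_tL^1_x([0,\infty)\times\R^3)$.
\end{corollary}

\begin{proof}
The two propositions give $[\beta]_T^2\le C(C_\varepsilon/T+\varepsilon[\beta]_T^2)$, and $[\beta]_T$ is finite. Taking $\varepsilon=1/(2C)$, we obtain $\int_0^T\beta^2\,dt\le2CC_\varepsilon$ for all $T$. Now use \eqref{Fbeta}.
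\end{proof}

\subsection{Third stage: Conservation of mass}

\begin{proposition}[The mass cannot disappear]\label{mass}
We have $T_+=\infty$ and $F\notin L^2_tL^1_x([0,\infty)\times\R^3)$.
\end{proposition}

This is proved in Section 7. It contradicts Corollary \ref{finite}, and Theorem \ref{main} follows.

\section{Splitting of the energy implies spacetime bound}

In this section we prove Proposition \ref{PS}. We first show that the nonlocal interaction between a fixed function and a locally vanishing sequence is negligible. Let $Y=\{f\in\HH:\nabla f\in L^6\}$.

\begin{lemma}\label{decouple}
Let $v\in Y$, and let $w_n$ be bounded in $Y$ with $w_n\to0$ in $H^1_{loc}$. Then $F(v+w_n)-F(v)-F(w_n)\to0$ in $\HH$.
\end{lemma}

\begin{proof}
By \eqref{n4} and density we may take $v\in C_c^\infty$. The $w_n$ are uniformly H\"older continuous, so they tend to zero locally uniformly. Hence
\[
a_n=|v+w_n|^p-|v|^p-|w_n|^p,\qquad b_n=g(v+w_n)-g(v)-g(w_n)
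\]
are supported in a fixed compact set and tend to zero in $H^1\cap L^\infty$. The expression in the lemma equals
\[
(K*a_n)g(v+w_n)+(\Phi(v)+\Phi(w_n))b_n+\Phi(v)g(w_n)+\Phi(w_n)g(v).
\]
The first two terms tend to zero by \eqref{prod}. For the third, apply \eqref{prod} inside and outside a large ball. Inside, $g(w_n)\to0$ in $H^1\cap L^\infty$. Outside, $\|\Phi(v)\|_\infty+\|\nabla\Phi(v)\|_{6/\gamma}$ is small.

For the fourth term it suffices that $\Phi(w_n)\to0$ in $H^1_{loc}$. Split $|w_n|^p$ by a smooth cutoff at a large radius $\ell$. The inner part tends to zero in $H^1$, and $K$ is locally integrable. On a fixed compact set, the potential of the outer part is bounded in $W^{1,\infty}$ by $C\||K|+|\nabla K|\|_{L^{6/\gamma}(|x|>\ell/2)}$, which tends to zero as $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PS}]
\emph{Step 1: Concentration.} As in \cite{MXZ}, we obtain concentration from a lower bound for the critical Lebesgue norm. Let $C_1$ be large, and choose $J_n=[0,\tau_n]$ with $\|u_n\|_{S(J_n)}=C_1$. By Lemma \ref{str} and \eqref{n3},
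\[
C_1\lesssim1+C_1^2\sup_{t\in J_n}\|u_n(t)\|_6^2 .
\]
Hence $\|u_n(t_n)\|_6\gtrsim1$ for some $t_n\in J_n$. Translate time so that $t_n$ becomes $0$. By \eqref{ref6}, after applying symmetries and passing to a subsequence, $u_n(0)\rightharpoonup\phi\ne0$. The original time origin is now some $s_n\le0$ with $\|u_n\|_{S([s_n,0])}\le C_1$. The $S$ norms on both sides of $0$ still tend to infinity.

\emph{Step 2: Splitting the energy.} Put $r_n=u_n(0)-\phi$. It is bounded in $L^6$ and tends to zero in $L^r_{loc}$ for $r<6$. Therefore $|u_n(0)|^p-|\phi|^p-|r_n|^p\to0$ strongly, and $|r_n|^p\rightharpoonup0$ weakly, in $L^{6/p}$. It follows that
\[
\|\nabla u_n(0)\|_2^2=\|\nabla\phi\|_2^2+\|\nabla r_n\|_2^2+o(1),\qquad E(u_n)=E(\phi)+E(r_n)+o(1).
\]
Suppose that $\|r_n\|_{\HH}$ stays away from zero along a subsequence. By \eqref{trap} and \eqref{coer}, for large $n$ both $\phi$ and $r_n$ lie in $\mathcal A$ and have energy at most $E_c-c$, with $c>0$ fixed. They generate global solutions $v$ and $w_n$ with bounded $X(\R)$ norms.

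\emph{Step 3: The two solutions decouple.} The derivatives $\partial_tw_n$ are bounded in $L^\infty_t\dot H^{-1}_x$. So, along a subsequence, $w_n(t)\rightharpoonup w(t)$ in $\HH$ for every $t$. Then $\Phi(w_n(t))$ converges weakly in $L^{6/\gamma}$ and $g(w_n(t))$ converges strongly in $L^{6/p}_{loc}$. Hence $F(w_n(t))\rightharpoonup F(w(t))$ in $L^{6/5}$, and $w$ satisfies \eqref{duhamel}. It has finite $X(\R)$ norm, so it is a solution by \eqref{n3}. As $w(0)=0$, uniqueness gives $w=0$.

The local smoothing estimate \cite{CS} states that $f\mapsto e^{it\Delta}f$ is bounded from $L^2$ to $L^2_{loc}(\R;H^{1/2}_{loc})$. Since $F(w_n)$ is bounded in $L^1_t\HH_x$, it shows that $w_n$ is bounded in $L^2_{loc}(\R;H^{3/2}_{loc})$. By interpolation, $w_n\to0$ in $L^2_{loc}(\R;H^1_{loc})$. Along a further subsequence, $w_n(t)\to0$ in $H^1_{loc}$ for almost every $t$.

Put $e_n=F(v+w_n)-F(v)-F(w_n)$. By \eqref{n4},
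\[
\|e_n(t)\|_{\HH}\lesssim\big(\|\nabla v(t)\|_6+\|\nabla w_n(t)\|_6\big)^{2-\theta}\|\nabla v(t)\|_6^\theta .
\]
Fix $\ell\ge1$. The integral of $\|e_n(t)\|_{\HH}$ over the times when $\|\nabla w_n\|_6>\ell\|\nabla v\|_6$ is $O(\ell^{-\theta})$. The integral over the other times tends to zero, by Lemma \ref{decouple} and dominated convergence. Thus $e_n\to0$ in $L^1_t\HH_x$. Lemma \ref{local}(iii), applied to $v+w_n$, now bounds $\|u_n\|_{S(\R)}$. This is a contradiction.

\emph{Step 4: Conclusion.} We have shown that $u_n(0)\to\phi$ in $\HH$. So $\phi\in\mathcal A$ and $E(\phi)\le E_c$. By Lemma \ref{local}, the solution $v$ with data $\phi$ has infinite $S$ norm on both sides of $0$. Hence $E(\phi)=E_c$ and $\phi\in\mathcal B$. Choose $s<0$ with $\|v\|_{S([s,0])}=2C_1$. Since $u_n\to v$ in $X([s,0])$, we have $s_n\in[s,0]$ for large $n$. A subsequence of $u_n(s_n)$ therefore converges to a point on the orbit of $v$, which lies in $\mathcal B$.
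\end{proof}

\section{Absence of radiation implies decay of low frequencies}

We prove Proposition \ref{decay}. By \eqref{nowaste} and the Bernstein and dispersive estimates,
\begin{equation}\label{disp}
\|P_Mu(t)\|_\infty\lesssim\int_0^\infty\min(M^3,s^{-3/2})\,\|P_MF(t+s)\|_1\,ds .
\end{equation}
We do not yet know that $F(t)\in L^1$. The next lemma shows that its dyadic pieces are integrable.

\begin{lemma}\label{piece}
With $l=P_{\le M}u(t)$ and $h=P_{>M}u(t)$,
\[
\|P_MF(t)\|_1\lesssim\|h\|_4^2+M^{-1}\|l\|_\infty\|l\|_6^{p-3}.
\]
\end{lemma}

\begin{proof}
Write $F=\Phi\,(g(u)-g(l))+\Phi\,g(l)$, where $\Phi=\Phi(u)$. By \eqref{n1} and \eqref{n2}, the $L^1$ norm of the first term is at most a constant times
\[
\big\||h|^{p-1}+|h||l|^{p-2}\big\|_{6/p}\lesssim\|h\|_4^2+\|h\|_2\|l\|_\infty\|l\|_6^{p-3},
\]
and $\|h\|_2\lesssim M^{-1}$. For the second term, $\|P_M(\Phi g(l))\|_1\lesssim M^{-1}\|\nabla(\Phi g(l))\|_1$, and
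\[
\|\nabla(\Phi g(l))\|_1\lesssim\|\Phi\|_{6/\gamma}\|\nabla l\|_2\|l\|_\infty\|l\|_6^{p-3}+\|\nabla\Phi\|_{6/(\gamma+2)}\|l\|_\infty\|l\|_6^{p-2}.
\]
We conclude by \eqref{n1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
For $\kappa>0$, let
\[
\beta_\kappa=\sup_{t\ge0}\sup_M\frac{\|P_Mu(t)\|_\infty}{M+\kappa M^{1/2}} .
\]
This is finite, since $\|P_Mu\|_\infty\lesssim M^{1/2}$. Given $\eta>0$, \eqref{param} provides a dyadic $M_0$ such that $\|P_{\le M}u(t)\|_{\HH}\le\eta$ for all $M\le M_0$ and $t\ge0$.

Let $M\le M_0$ and $B=\beta_\kappa(1+\kappa M^{-1/2})$. Summing dyadic pieces gives $\|P_{\le M}u\|_\infty\lesssim MB$. Applying \eqref{ref4} to $(P_{\le M_0}-P_{\le M})u$, and interpolating between $L^2$ and $L^6$ for $P_{>M_0}u$, we get
\[
\|P_{>M}u\|_4^2\lesssim\eta B+M_0^{-1/2}.
\]
The kernel in \eqref{disp} has integral $O(M)$. So Lemma \ref{piece} yields
\[
\|P_Mu(t)\|_\infty\lesssim M\big((\eta+\eta^{p-3})B+M_0^{-1/2}\big).
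\]
For $M>M_0$ we simply have $\|P_Mu\|_\infty\lesssim MM_0^{-1/2}$. Hence $\beta_\kappa\lesssim(\eta+\eta^{p-3})\beta_\kappa+M_0^{-1/2}$. Fixing $\eta$ small bounds $\beta_\kappa$ independently of $\kappa$. Letting $\kappa\to0$, we see that $\beta$ is bounded.

By \eqref{Fbeta}, $f(t)=\|F(t)\|_1$ is now bounded as well. The kernel in \eqref{disp} is decreasing, so $\beta\lesssim f^*$. Next, given $\eta>0$, we split $u(t)$ at a frequency comparable to $c(\eta)N(t)$, below which its $\HH$ norm is at most $\eta$. Then \eqref{n2} and \eqref{ref4} give
\begin{equation}\label{fsplit}
f(t)\lesssim\eta\beta(t)+C(\eta)\lambda(t)^{1/2}.
\end{equation}

Finally, $[f^*]_T\lesssim[f]_T$. Indeed, let $T'\ge T$ and $0\le t\le T'$. Averages of $f$ over intervals centered at $t$ of radius at least $T'$ are at most $[f]_T$. The other averages are at most $(f1_{[0,2T']})^*(t)$, to which the $L^2$ maximal theorem applies. With \eqref{fsplit} we obtain $[\beta]_T\lesssim\eta[\beta]_T+C(\eta)[\lambda^{1/2}]_T$. It remains to take $\eta$ small.
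\end{proof}

\section{The interaction Morawetz estimate}

This section is devoted to Proposition \ref{mor}.

\subsection{Interaction Morawetz: The planar virial functional}

For a smooth vector field $X$ with bounded gradient, put $z=x-x'$ and
\begin{gather*}
k_X(x,x')=(p-2)\,\nabla\cdot X(x)+\gamma\frac{(X(x)-X(x'))\cdot z}{|z|^2},\\
\mathcal N_X(f)=\frac1p\iint k_X(x,x')\frac{|f(x)|^p|f(x')|^p}{|z|^\gamma}\,dxdx' .
\end{gather*}
For a real symmetric matrix $B$, write $k_B$ and $\mathcal N_B$ when $X(x)=Bx$. For real $f\in\HH$, define
\[
\mathcal V_B(f)=2\int B\nabla f\cdot\nabla f\,dx+\mu\,\mathcal N_B(f).
\]
For isotropic dilations and local nonlinearities, it is known that the sign of such a functional below the ground state does not depend on the choice of scaling \cite{IMN}. We need the following anisotropic and nonlocal statement.

\begin{lemma}\label{planar}
If $f\in\mathcal A$ is real and nonzero, then $\mathcal V_{\Pi_\omega}(f)>0$ for every $\omega\in S^2$.
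\end{lemma}

\begin{proof}
We may take $\omega=e_3$ and write $x=(x_\perp,x_3)$. Since $0\ne f\in L^6$, we have $A:=\|\nabla_\perp f\|_2^2>0$. This settles the case $\mu=1$, because $k_{\Pi_\omega}\ge0$.

Let $\mu=-1$ and $f_s(x)=e^sf(e^sx_\perp,x_3)$. Put
\[
r_s^2=e^{-2s}|z_\perp|^2+z_3^2,\qquad\vartheta_s=e^{-2s}|z_\perp|^2r_s^{-2}\in[0,1].
\]
Then $\partial_s\log r_s=-\vartheta_s$ and $\partial_s\vartheta_s=-2\vartheta_s(1-\vartheta_s)$. A change of variables gives
\[
\|\nabla f_s\|_2^2=e^{2s}A+\|\partial_3f\|_2^2,\qquad
\mathcal P(f_s)=e^{(2p-4)s}\iint r_s^{-\gamma}|f(x)|^p|f(x')|^p\,dxdx' .
\]
Therefore $\frac d{ds}E(f_s)=e^{2s}(A-q(s))$, where
\[
q(s)=\frac1{2p}\iint e^{(2p-6)s}r_s^{-\gamma}(2p-4+\gamma\vartheta_s)\,|f(x)|^p|f(x')|^p\,dxdx' .
\]
In particular, $\mathcal V_{\Pi_\omega}(f)=2(A-q(0))$. The logarithmic derivative in $s$ of the integrand is
\[
2p-6+\gamma\vartheta_s-\frac{2\gamma\vartheta_s(1-\vartheta_s)}{2p-4+\gamma\vartheta_s}\ \ge\ 2p-6>0,
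\]
because $2p-4>2$. So $q$ is increasing.

Suppose that $\mathcal V_{\Pi_\omega}(f)\le0$. Then $E(f_s)\le E(f)<E(W)$ for all $s\ge0$. But $\|\nabla f_s\|_2$ starts below $\|\nabla W\|_2$ and tends to infinity. When the two are equal, \eqref{trap} gives $E(f_s)\ge E(W)$, a contradiction.
\end{proof}

\subsection{Interaction Morawetz: The weight}

Let $\varphi\in C_c^\infty(\R^3)$ be radial, nonincreasing, and positive exactly on $\{|x|<2\}$. Then $b=\varphi*\varphi$ is radial, nonincreasing, and positive exactly on $\{|x|<4\}$, and $\hat b\ge0$. Let $a$ be a radial function with
\[
\nabla a(x)=x\,\tilde b(x),\qquad\tilde b(x)=\int_0^1b(sx)\,ds .
\]
We have $\tilde b\ge b$ and $\tilde b\sim(1+|x|)^{-1}$, and $\tilde b$ is a multiple of $|x|^{-1}$ for $|x|\ge4$. Differentiating,
\begin{equation}\label{hess}
\nabla^2a=b\,\mathrm{Id}+(\tilde b-b)\,\Pi_{x/|x|},\qquad\Delta a=b+2\tilde b .
\end{equation}
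In particular, $\Delta^2a\in C_c^\infty$. For $R>0$, put $a_R(x)=Ra(x/R)$. Uniformly in $R$,
\begin{equation}\label{abound}
|\nabla^ka_R(x)|\lesssim(R+|x|)^{1-k}\quad(k=1,2,3),\qquad\|\Delta^2a_R\|_1\lesssim1 .
\end{equation}
For a locally integrable $\rho\ge0$, define
\[
Z_R(\rho)=R^{-3}\iint_{|x-y|\le4R}\rho(x)\rho(y)\,dxdy,\qquad m_R\rho(y)=\sup_{r\ge R}r^{-3}\int_{B(y,r)}\rho .
\]

\begin{lemma}\label{bilap}
There are absolute constants $c_1,C_2>0$ such that, for $0\le\rho\in L^1$,
\[
-\frac12\iint\Delta^2a_R(x-y)\rho(x)\rho(y)\,dxdy\ge c_1Z_R(\rho),\qquad\int\rho\,m_R\rho\le C_2Z_R(\rho).
\]
\end{lemma}

\begin{proof}
By scaling, let $R=1$. By \eqref{hess}, the Fourier transform of $-\Delta^2a$ is
\[
|\xi|^2\hat b(\xi)+2\int_{|\xi|}^\infty k\,\hat b(k)\,dk .
\]
It is continuous and strictly positive, since $\hat b\ge0$ is real analytic and not identically zero. Choose a Schwartz function $\psi\ge1_{B(0,4)}$ with $\hat\psi$ compactly supported. By Plancherel's theorem, the left side of the first inequality dominates a positive multiple of $\iint\psi(x-y)\rho(x)\rho(y)\ge Z_1(\rho)$.

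Let $\rho_1=1_{B(0,1)}*\rho$. If $|y-y'|\le1$ and $r\ge1$, then $\int_{B(y,r)}\rho\lesssim\int_{B(y',3r)}\rho_1$. So $m_1\rho(y)\lesssim\rho_1^*(y')$. Averaging in $y'$,
\[
\int\rho\,m_1\rho\lesssim\int\rho_1\rho_1^*\lesssim\|\rho_1\|_2^2\lesssim Z_1(\rho).\qedhere
\]
\end{proof}

\subsection{Interaction Morawetz: Coercivity}

For $y\in\R^3$ and $R>0$, write
\[
X_y(x)=\nabla a_R(x-y),\quad w_y(x)=\frac1{R+|x-y|},\quad D_y(f)=\int\nabla^2a_R(x-y)\nabla f\cdot\nabla f\,dx .
\]
Then
\begin{equation}\label{kbound}
|k_{X_y}(x,x')|\lesssim w_y(x).
\end{equation}
Indeed, use the bound on $\nabla^2a_R$ when $|x-x'|\le1/(2w_y(x))$, and the bound on $\nabla a_R$ otherwise.

The following inequality will control the focusing term away from the region where the solution concentrates.

\begin{lemma}\label{weighted}
For nonnegative $f$ in a bounded subset of $\HH$ and measurable $U\subset\R^3$,
\[
\int_Uw_y\,\Phi(f)f^p\,dx\lesssim\|f\|_{L^6(U)}^{p-3}\big(D_y(f)+m_R(f^2)(y)\big).
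\]
\end{lemma}

\begin{proof}
Take $y=0$ and $r_k=2^kR$. Let $A_0=B(0,R)$ and $\tilde A_0=B(0,2R)$. For $k\ge1$, let $A_k=\{r_k/2\le|x|<r_k\}$ and $\tilde A_k=\{r_k/4<|x|<2r_k\}$. Put
\[
e_k=\|\nabla f\|_{L^2(\tilde A_k)}+r_k^{-1}\|f\|_{L^2(\tilde A_k)} .
\]
Hardy's inequality gives $\sum e_k^2\lesssim1$.

Rescaling each coordinate in Sobolev's inequality gives $\|v\|_6^3\lesssim\prod_{i=1}^3\|\partial_iv\|_2$. We apply this in polar coordinates on the unit annulus, with a finite partition of unity, and then rescale. For $k\ge1$ we obtain
\[
\|f\|_{L^6(A_k)}^3\lesssim e_k\Big(\|\Pi_{x/|x|}\nabla f\|_{L^2(\tilde A_k)}^2+r_k^{-2}\|f\|_{L^2(\tilde A_k)}^2\Big).
\]
For $k=0$ the same holds with the full gradient. By \eqref{hess}, $\nabla^2a_R\gtrsim r_k^{-1}\Pi_{x/|x|}$ on $\tilde A_k$, and $\nabla^2a_R\gtrsim R^{-1}\mathrm{Id}$ on $\tilde A_0$. Hence
\[
r_k^{-1}\|f\|_{L^6(A_k)}^3\lesssim e_k\big(D_0(f)+m_R(f^2)(0)\big),\qquad k\ge0 .
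\]
By H\"older's inequality on each $A_k$, the integral in the lemma is at most a constant times
\[
\big(D_0(f)+m_R(f^2)(0)\big)\sum_k\|\Phi(f)\|_{L^{6/\gamma}(A_k)}\,\|f\|_{L^6(A_k\cap U)}^{p-3}\,e_k .
\]
Since $\frac\gamma6+\frac{p-3}6+\frac12=1$, the sum is $O(\|f\|_{L^6(U)}^{p-3})$.
\end{proof}

\begin{lemma}\label{coercive}
There are $c_2,\eta_0>0$ and $\Lambda\ge2$ with the following property. If $\phi\in\mathcal K$, $\|h-\phi\|_{\HH}\le\eta_0$ and $R\ge\Lambda^2$, then $\int_{B(0,\Lambda)}|h|^2\ge c_2$ and, for all $y\in\R^3$,
\[
2D_y(|h|)+\mu\,\mathcal N_{X_y}(h)\ \ge\ \frac{c_2}{R+|y|}-\frac{c_1}{2C_2}\,m_R(|h|^2)(y).
\]
\end{lemma}

\begin{proof}
Put $f=|h|$. The map $v\mapsto|v|$ is continuous on $\HH$. It preserves $\mathcal A$, since it preserves $\mathcal P$ and does not increase the gradient. By Lemma \ref{planar} and the compactness of $\mathcal K\subset\mathcal A\setminus\{0\}$, we have $\mathcal V_{\Pi_\omega}(f)\ge c>0$ for all $\omega$, provided $\eta_0$ is small.

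Let $B=\nabla^2a_R(-y)$ and $w=w_y(0)\sim\tr B$. By \eqref{hess} and $\mathrm{Id}=\frac12\sum_i\Pi_{e_i}$, the matrix $B$ is a nonnegative combination of matrices $\Pi_\omega$. Since $\mathcal V_B$ is linear in $B$,
\begin{equation}\label{VB}
\mathcal V_B(f)\gtrsim w .
\end{equation}

Let $\Omega=B(0,\Lambda)$ and $\tau=\Lambda^{-1}+\|f\|_{L^6(\Omega^c)}+\|\nabla f\|_{L^2(\Omega^c)}$. By compactness, $\tau$ is as small as we wish if $\Lambda$ is large and $\eta_0$ is small. By \eqref{abound}, for $x\in\Omega$ we have $w_y(x)\sim w$ and
\[
|\nabla^2a_R(x-y)-B|\lesssim\Lambda w^2\le\tau w .
\]
As $\nabla^2a_R\ge0$, it follows that $D_y(f)\ge\int B\nabla f\cdot\nabla f\,dx-C\tau w$. It also follows that $|k_{X_y}-k_B|\lesssim\tau w$ on $\Omega\times\Omega$.

The part of $\mathcal N_B(f)$ outside $\Omega\times\Omega$ is $O(\tau^pw)$ by the Hardy--Littlewood--Sobolev inequality. By \eqref{kbound}, so is the part of $\mathcal N_{X_y}(f)$ with $x\in\Omega$ and $x'\notin\Omega$. To the part with $x\notin\Omega$ we apply \eqref{kbound} and Lemma \ref{weighted}. Thus
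\[
|\mathcal N_{X_y}(f)-\mathcal N_B(f)|\lesssim\tau w+\tau^{p-3}\big(D_y(f)+m_R(f^2)(y)\big).
\]
For small $\tau$ we can apply the lower bound for $D_y(f)$ to $(2-C\tau^{p-3})D_y(f)$. This gives
\[
2D_y(f)+\mu\,\mathcal N_{X_y}(f)\ge\mathcal V_B(f)-C(\tau+\tau^{p-3})w-C\tau^{p-3}m_R(f^2)(y).
\]
With \eqref{VB}, this proves the second assertion. The first holds for large $\Lambda$ and small $\eta_0$, because $\mathcal K$ is compact and does not contain $0$.
\end{proof}

\subsection{Interaction Morawetz: The radius}

Fix $c_0>0$ with $c_0^2\|b\|_\infty\le2c_1$. For $t\ge0$, define $R(t)>0$ by
\[
R(t)^2=\max_{s\ge0}\big(\Lambda^4\lambda(s)^2-c_0|t-s|\big).
\]
The maximum exists because $\lambda$ is continuous and bounded. The function $R^2$ is Lipschitz with constant $c_0$, so
\begin{equation}\label{Rprop}
R\ge\Lambda^2\lambda,\qquad|R'|\le\frac{c_0}{2R}\quad\text{a.e.}
\end{equation}

\begin{lemma}\label{radius}
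For all $T>0$, $\displaystyle\int_0^T\lambda\,dt\lesssim1+\int_0^T\frac{\lambda^2}R\,dt$.
\end{lemma}

\begin{proof}
Let $0\le t\le T$, and let $s$ attain the maximum defining $R(t)$. Then $\lambda(t)\le\lambda(s)$ and $|t-s|\lesssim\lambda(s)^2$. Moreover,
\[
R(s)^2\le R(t)^2+c_0|t-s|=\Lambda^4\lambda(s)^2 .
\]
By \eqref{const}, on $[s,s+\delta_0\lambda(s)^2]$ we therefore have $\lambda\sim R\sim\lambda(s)$. This interval lies within distance $C\lambda(s)^2\le C$ of $t$. Hence
\[
\lambda(t)^{1/2}\lesssim\big(\lambda R^{-1/2}1_{[0,T+C]}\big)^*(t).
\]
We conclude by the $L^2$ maximal theorem and the bound $\lambda^2/R\le1$.
\end{proof}

\subsection{Interaction Morawetz: The main terms}

For a small dyadic $L$, put $l=P_{\le L}u$, $h=P_{>L}u$ and $F_L=P_{\le L}F$. By \eqref{param} and the compactness of $\mathcal K$,
\begin{equation}\label{eta}
\eta:=\sup_{t\ge0}\big(\|l(t)\|_{\HH}+L\|h(t)\|_2\big)\longrightarrow0\qquad\text{as }L\to0 .
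\end{equation}
We assume that $\eta\le\min(\eta_0,1)$. The function $R(t)$ and all implicit constants below are independent of $L$.

Let $\rho=|h|^2$ and $j=\im(\bar h\nabla h)$. Let $\nu=j/\rho$ where $h\ne0$, and $\nu=0$ elsewhere. By the Cauchy--Schwarz and Hardy inequalities,
\begin{equation}\label{dens}
\|\rho\|_1\le\eta^2L^{-2},\qquad\|j\|_1+\sup_x\int\frac{\rho(y)}{|x-y|}\,dy\lesssim\eta L^{-1}.
\end{equation}
The interaction Morawetz functional
\[
\mathcal M(t)=\iint\rho(t,y)\,\nabla a_{R(t)}(x-y)\cdot j(t,x)\,dxdy
\]
thus satisfies $|\mathcal M|\lesssim L^{-3}$.

We have $ih_t+\Delta h=G:=\mu(F-F_L)$, and hence
\begin{align*}
\partial_t\rho&=-2\nabla\cdot j+2\im(\bar hG),\\
\partial_tj&=-2\nabla\cdot\re(\nabla\bar h\otimes\nabla h)+\tfrac12\nabla\Delta\rho+\re(\bar G\nabla h-\bar h\nabla G).
\end{align*}
Introduce the antisymmetric pairing
\[
\langle G,h\rangle_y=\re\int\bar G\,\big(2X_y\cdot\nabla h+(\nabla\cdot X_y)h\big)\,dx .
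\]
We differentiate $\mathcal M$ and integrate by parts. Since $h\in C_tH^1_x$ and $G\in L^1_{loc}H^1_x$, this is justified by replacing $(h,G)$ with $(P_{\le M}h,P_{\le M}G)$ and letting $M\to\infty$. We then use
\[
\re(\nabla\bar h\otimes\nabla h)=\nabla|h|\otimes\nabla|h|+\rho\,\nu\otimes\nu
\]
and symmetrize in $x,y$. With $\zeta=\nu(x)-\nu(y)$ and the weight evaluated at $x-y$, we find that $\mathcal M$ is locally absolutely continuous and
\begin{align}
\mathcal M'={}&\iint\rho(x)\rho(y)\Big(\nabla^2a_R\,\zeta\cdot\zeta+\tfrac12\partial_t\nabla a_R\cdot\zeta-\tfrac12\Delta^2a_R\Big)\,dxdy\label{M1}\\
&+\int\rho(y)\big(2D_y(|h|)+\mu\,\mathcal N_{X_y}(h)\big)\,dy\label{M2}\\
&+\int\rho(y)\big(\langle G,h\rangle_y-\mu\,\mathcal N_{X_y}(h)\big)\,dy\label{M3}\\
&+2\iint\im(\bar hG)(y)\,\nabla a_R\cdot j(x)\,dxdy .\label{M4}
\end{align}

Write $b_R=b((x-y)/R)$. By \eqref{hess}, $\nabla^2a_R\ge R^{-1}b_R\,\mathrm{Id}$. Also $\partial_t\nabla a_R=-R'R^{-2}b_R\,(x-y)$, and $|x-y|\le4R$ on the support of $b_R$. By \eqref{Rprop}, the first two terms in the bracket of \eqref{M1} add up to at least
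\[
R^{-1}b_R\big(|\zeta|^2-2|R'||\zeta|\big)\ge-R^{-1}b_R|R'|^2\ge-\tfrac14c_0^2R^{-3}b_R .
\]
By Lemma \ref{bilap} and the choice of $c_0$, the term \eqref{M1} is therefore at least $\frac12c_1Z_R(\rho)$.

To \eqref{M2} we apply Lemma \ref{coercive}, rescaled and translated according to \eqref{param}. This is allowed by \eqref{Rprop} and \eqref{eta}. Using Lemma \ref{bilap} again, we see that \eqref{M2} is at least
\[
c_2\int\frac{\rho(y)}{R+|y-x(t)|}\,dy-\tfrac12c_1Z_R(\rho)\ \ge\ \frac{c_2^2\lambda^2}{2R}-\tfrac12c_1Z_R(\rho).
\]
Consequently,
\begin{equation}\label{mainterms}
\eqref{M1}+\eqref{M2}\ \gtrsim\ \lambda^2/R .
\end{equation}

\subsection{Interaction Morawetz: The error terms}

We claim that, for almost every $t\ge0$,
\begin{equation}\label{errors}
|\eqref{M3}|+|\eqref{M4}|\lesssim\eta\,\beta(t)^2 .
\end{equation}
Summing dyadic pieces gives
\begin{equation}\label{low}
\|l\|_\infty\lesssim L\beta,\qquad\|\nabla l\|_\infty\lesssim L^2\beta,\qquad\|\Delta^{-1}h\|_\infty\lesssim L^{-1}\beta .
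\end{equation}
By Bernstein's inequality and \eqref{Fbeta}, $\|\nabla^mF_L\|_1\lesssim L^m\beta$ and $\|\nabla^mF_L\|_\infty\lesssim L^{m+3}\beta$. Splitting the integral at $|x-y|=1/L$, we obtain
\begin{equation}\label{FL}
\sup_y\int\frac{|\nabla^mF_L(x)|}{|x-y|^k}\,dx\lesssim L^{m+k}\beta,\qquad0\le k\le2,\quad0\le m\le3 .
\end{equation}

\emph{The momentum error \eqref{M3}.} We symmetrize the nonlocal force, as is done for the cubic Hartree equation in \cite{MXZ}. Let $\sigma=|u|^p$, which lies in $W^{1,6/p}$ for almost every $t$. With $X=X_y$,
\[
\int(K*\sigma)\,X\cdot\nabla\sigma=-\int(\nabla\cdot X)(K*\sigma)\sigma+\frac\gamma2\iint\frac{(X(x)-X(x'))\cdot z}{|z|^{\gamma+2}}\,\sigma(x)\sigma(x').
\]
For $\sigma\in C_c^\infty$ this follows by integrating by parts with the kernel $(|z|^2+\epsilon)^{-\gamma/2}$ and letting $\epsilon\to0$. Both sides are continuous on $W^{1,6/p}$, so it holds in general. Therefore
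\[
\langle F,u\rangle_y=\int(K*\sigma)\Big(\frac2pX\cdot\nabla\sigma+(\nabla\cdot X)\sigma\Big)\,dx=\mathcal N_{X_y}(u).
\]
The bracket in \eqref{M3} is thus $\mu$ times
\[
\big(\mathcal N_{X_y}(u)-\mathcal N_{X_y}(h)\big)-\langle F,l\rangle_y+\langle h,F_L\rangle_y .
\]

By \eqref{kbound}, \eqref{dens} and the Hardy--Littlewood--Sobolev inequality, the first of these three terms contributes at most a constant times
\[
\frac\eta L\big\||u|^p-|h|^p\big\|_{6/p}\lesssim\frac\eta L\|l\|_\infty\big\||u|^{p-1}+|h|^{p-1}\big\|_{6/p}\lesssim\eta\beta\|u\|_4^2\lesssim\eta\beta^2 .
\]
Here we used \eqref{n2}, \eqref{low} and \eqref{Fbeta}. By \eqref{abound} and \eqref{dens}, the second contributes at most a constant times
\[
\|F\|_1\big(\eta^2L^{-2}\|\nabla l\|_\infty+\eta L^{-1}\|l\|_\infty\big)\lesssim\eta\beta^2 .
\]
For the third, put $H_y=2X_y\cdot\nabla F_L+(\nabla\cdot X_y)F_L$. By \eqref{abound} and \eqref{FL},
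\[
\|\Delta H_y\|_1\lesssim\sum_{k=0}^2\int\frac{|\nabla^{3-k}F_L|}{|x-y|^k}\,dx+\|\Delta^2a_R\|_1\|F_L\|_\infty\lesssim L^3\beta .
\]
Hence $|\langle h,F_L\rangle_y|\le\|\Delta^{-1}h\|_\infty\|\Delta H_y\|_1\lesssim L^2\beta^2$. Integration against $\rho(y)$ gives $O(\eta^2\beta^2)$.

\emph{The mass error \eqref{M4}.} Since $\bar uF$ is real,
\[
\im(\bar hG)=-\mu\im(\bar lF+\bar hF_L).
\]
The first term contributes $O(\|j\|_1\|l\|_\infty\|F\|_1)=O(\eta\beta^2)$. For the second, \eqref{abound} and \eqref{FL} give $\|\Delta(\nabla a_R(x-\cdot)F_L)\|_1\lesssim L^2\beta$, uniformly in $x$. Its contribution is therefore $O(\|j\|_1\|\Delta^{-1}h\|_\infty L^2\beta)=O(\eta\beta^2)$. This proves \eqref{errors}.

\begin{proof}[Proof of Proposition \ref{mor}]
Integrate $\mathcal M'$ over $[0,T]$. By \eqref{mainterms}, \eqref{errors} and Lemma \ref{radius},
\[
\int_0^T\lambda\,dt\lesssim1+L^{-3}+\eta\int_0^T\beta^2\,dt .
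\]
The implicit constant does not depend on $L$ or $T$. By \eqref{eta}, it suffices to choose $L$ small in terms of $\varepsilon$.
\end{proof}

\section{Preventing the loss of mass}

It remains to prove Proposition \ref{mass}. Suppose that it fails. Then, for every dyadic $M$,
\[
P_{\le M}F\in L^2_tL^{6/5}_x([0,T_+)\times\R^3).
\]
Indeed, if $T_+<\infty$ this follows from \eqref{n1}. If $F\in L^2_tL^1_x$, it follows from Bernstein's inequality. By \eqref{nowaste} and Lemma \ref{str},
\[
\|u(t)\|_2\le\|P_{\le M}u(t)\|_2+\|P_{>M}u(t)\|_2\lesssim\|P_{\le M}F\|_{L^2_tL^{6/5}_x([t,T_+)\times\R^3)}+M^{-1}.
\]
In particular $u(t)\in L^2$, so its mass is conserved. Letting first $t\uparrow T_+$ and then $M\to\infty$, we find that the mass is zero. This contradicts $E(u)=E_c>0$. Proposition \ref{mass} is proved, and with it Theorem \ref{main}. \qed

\end{document}
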